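# Local contractibility, fragmentation and simplicity for contact homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a contact version of the Černavskii–Edwards–Kirby theorem in every dimension. The $C^0$-closure of the contactomorphism group of a closed contact manifold is locally contractible. Its identity component has the fragmentation property and is a simple group. Contact homeomorphisms satisfy isotopy extension, and $C^0$-small smooth contact isotopies can be cut off smoothly with $C^0$ control. No assumption is made on conformal factors.

## 1. Introduction

Müller and Spaeth [MS] studied the transformation groups of topological contact dynamics. They considered limits of contactomorphisms whose conformal factors converge, and time-one maps of isotopies whose Hamiltonians also converge. They proved that the latter group is locally path connected in a topology defined using those Hamiltonians.

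In later work, a *contact homeomorphism* has come to mean any homeomorphism that is a uniform limit of contactomorphisms. We prove the basic structure theorems for this larger group, in the uniform topology.

### Notation

Throughout, $(M,\xi)$ is a connected cooriented contact manifold without boundary, of dimension $2n+1\ge3$. An *embedding* is an injective continuous map from an open subset of a manifold into a manifold of the same dimension. Spaces of embeddings carry the compact-open topology. An embedding is **$C^0$-contact** if every point has a neighbourhood on which it is a uniform limit of smooth contact embeddings.

For $U\subset M$ open, $\mathrm{Cont}_0(U)$ is the group of time-one maps of smooth contact isotopies compactly supported in $U$. Let $\mathcal H_0(U)$ be the group of homeomorphisms of $M$ that are uniform limits of elements of $\mathrm{Cont}_0(V)$ for some open $V\Subset U$. For closed $M$ we have
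$$\mathcal H_0(M)\subset\mathcal H(M)\subset\mathcal H^{\rm loc}(M),$$
where $\mathcal H(M)$ is the closure of $\mathrm{Cont}(M)$ in $\mathrm{Homeo}(M)$, and $\mathcal H^{\rm loc}(M)$ consists of all $C^0$-contact homeomorphisms.

Fix a Carnot–Carathéodory metric $d$ associated with $\xi$. It induces the manifold topology. Write $B(x,r)$ for open balls and $N_r(K)$ for open neighbourhoods. Put
$$|h|_A=\sup\{d(h(x),x):x\in A\cap\operatorname{dom}h\},\qquad |h|=|h|_{\operatorname{dom}h},$$
with $\sup\emptyset=0$.

### Results

**Theorem A.**

1. If $M$ is closed, then $\mathcal H_0(M)$, $\mathcal H(M)$ and $\mathcal H^{\rm loc}(M)$ are locally contractible. The first is open in the other two and is their identity component.
2. For every $M$ and every open cover $\{U_i\}$, the subgroups $\mathcal H_0(U_i)$ generate $\mathcal H_0(M)$.
3. For every $M$, the group $\mathcal H_0(M)$ is simple.

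In particular, the local and global definitions of a contact homeomorphism agree on the identity component. Theorem A follows from a controlled extension theorem.

**Theorem B.** Let $U_1,\dots,U_q\subset M$ be open sets covering a compact set $K$. Let $U=\bigcup U_i$ and $\eta>0$. There are $\varepsilon_0,C>0$ such that to every $C^0$-contact embedding $h:U\to M$ with $|h|<\varepsilon_0$ one can assign $g_i\in\mathcal H_0(U_i)$ satisfying:

1. $h=g_1\cdots g_q$ on $K$;
2. $|g_i|\le C|h|$;
3. $g_i(x)=x$ whenever $|h|_{B(x,\eta)}=0$;
4. $g_i$ depends continuously on $h$, and is supported in a compact subset of $U_i$ independent of $h$.

There is also an entirely smooth statement.

**Theorem C.** For $K,U_i,U$ as above there are $\varepsilon_0,C>0$ with the following property. Let $h_t:U\to M$, $t\in[0,1]$, be a smooth family of contact embeddings starting at the inclusion, with $\varepsilon=\sup_t|h_t|<\varepsilon_0$. Then there are smooth contact isotopies $g_{i,t}$, starting at the identity and compactly supported in $U_i$, such that $h_t=g_{1,t}\cdots g_{q,t}$ on $K$ and $|g_{i,t}|\le C\varepsilon$.

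**Theorem D.**

1. Let $h_t:U\to M$, $t\in[0,1]$, be a continuous family of $C^0$-contact embeddings starting at the inclusion. On any compact $K\subset U$ it agrees with a continuous path in $\mathcal H_0(M)$ starting at the identity.
2. If $M$ is closed, every $h\in\mathcal H_0(M)$ is the uniform limit, as $t\to1$, of a smooth contact isotopy $(\varphi_t)_{0\le t<1}$ with $\varphi_0=\mathrm{id}$. For small $|h|$ one can take $|\varphi_t|\le C|h|$, with $C$ independent of $h$. Hence $\mathrm{Cont}(M)$ and $\mathrm{Cont}_0(M)$ are locally path connected in the $C^0$ topology.
3. If $M$ is closed, every continuous path in $\mathcal H^{\rm loc}(M)$ starting at the identity is a uniform limit of smooth contact isotopies.

In Section 7 we localize contact homeomorphisms to Darboux balls. This extends the coisotropic rigidity theorem of [AIKL] from cosphere bundles to all contact manifolds.

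### Previous work

Local contractibility is due to Černavskii [Č] and Edwards–Kirby [EK] for homeomorphisms, to Sullivan [Su] in the Lipschitz and quasiconformal categories, and to Fathi [Fa] for measure-preserving homeomorphisms. Hamiltonian $C^0$-fragmentation is known on surfaces; see [Sey, Ser]. Rybicki [R] proved that the smooth group $\mathrm{Cont}_0(M)$ is simple. In contrast with Theorem A(3), the group of compactly supported area-preserving homeomorphisms of the disc is not simple [CHS].

Serraille and Stojisavljević [SS, §1.3] record fragmentation of contact homeomorphisms as an open problem. Theorem A(2) solves it for closed manifolds, and for limits with a common compact support on open manifolds.

Asano, Ike, Kuo and Li [AIKL, §1.2] identify two further obstacles: cutting off a contactomorphism with $C^0$ control, and joining a $C^0$-small contactomorphism to the identity by a $C^0$-small isotopy. Theorems B and D(2) do both in the topological category. To my knowledge, all three parts of Theorem A are new.

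The results have two limits. The factors in Theorem B need not be smooth when $h$ is smooth. They also carry no bound on conformal factors, so we do not decide whether the smaller group of time-one maps in [MS] is the identity component of their automorphism group.

### The idea

Conjugating $h$ by a contraction of ratio $e^{-L}$ reduces its displacement by the factor $e^{-L}$ near the centre of the contraction. A telescoping product of $O(L)$ conjugates of $h^{\pm1}$ interpolates between $h$ and this smaller copy. We perform this operation at all points of a fine net. Only boundedly many operations overlap, so the cost is polynomial in $L$ while the gain is exponential. We then iterate.

The telescoping product is a finite Eilenberg swindle, related to the wrapping constructions in [Si]. The iteration is in the spirit of [Č] and of squeezing in controlled topology.

## 2. Preliminaries

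Let $\mathbb H=\mathbb R^{2n}\times\mathbb R$ be the Heisenberg group, with product and left-invariant contact form
$$(w,z)(w',z')=\bigl(w+w',\,z+z'+\tfrac12\omega(w,w')\bigr),\qquad \alpha=dz-\tfrac12\omega(w,dw).$$
On $\mathbb H$ we use a left-invariant Carnot–Carathéodory metric, which is a proper length metric. The contact automorphism $\delta_s(w,z)=(sw,s^2z)$ multiplies distances by $s$. A contactomorphism whose differential has norm at most $2$ on $\xi$ is $2$-Lipschitz.

For $a\in\mathbb H$ put
$$\phi_a^t(x)=a\,\delta_{e^{-t}}(a^{-1}x),$$
and let $X_a$ be the contact vector field generating this flow. If $A$ is a composition of left translations and dilations, then
$$A_*X_a=X_{A(a)}.\tag{1}$$

For a contact vector field $X$ and a function $\chi$, let $\chi\bullet X$ be the contact vector field with Hamiltonian $\chi\,\alpha(X)$. Its restriction to an open set depends only on the restrictions of $\chi$ and $X$.

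A *Darboux ball* $\Omega\subset M$ is the image of an open Euclidean ball centred at $0\in\mathbb H$ under a contact embedding defined near its closure. We identify $\Omega$ with that ball. The metrics of $M$ and $\mathbb H$ are bi-Lipschitz equivalent on $\overline\Omega$.

We use two standard smooth facts. First, $\mathrm{Cont}_0(M)$ acts transitively on $M$. Second, if $U=\bigcup O_i$ with $O_i$ open, then the groups $\mathrm{Cont}_0(O_i)$ generate $\mathrm{Cont}_0(U)$. This is smooth fragmentation [R, Lemma 5.2].

**Lemma 1.**

(a) Suppose an embedding $h$ into $\mathbb H$ is defined on $B(y,4\varepsilon)\subset\mathbb H$ and $|h|_{B(y,4\varepsilon)}\le\varepsilon$. Then $y$ lies in its image, and $d(h^{-1}(y),y)\le\varepsilon$.

(b) Suppose embeddings $f_j$ converge locally uniformly to an embedding $f$. Then each compact subset of the image of $f$ eventually lies in the image of $f_j$, and $f_j^{-1}\to f^{-1}$ uniformly on it.

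*Proof.* By invariance of domain, $h(B(y,3\varepsilon))$ is open. It meets the connected set $B(y,2\varepsilon)$, and its frontier does not. It therefore contains $y$, which gives (a). For (b), apply (a) in charts to $f_jf^{-1}$. ∎

It follows that compositions and inverses of $C^0$-contact embeddings are $C^0$-contact.

For a homeomorphism $g$ compactly supported in a Darboux ball $\Omega$, the Alexander trick gives
$$g^{(s)}=\delta_sg\delta_s^{-1}\quad(0<s\le1),\qquad g^{(0)}=\mathrm{id}.$$
These maps are compactly supported in $\Omega$ and depend continuously on $(s,g)$. In the metric of $\mathbb H$ we have $|g^{(s)}|=s|g|$.

**Lemma 2.** Every $C^0$-contact homeomorphism $g$ compactly supported in a Darboux ball $\Omega$ belongs to $\mathcal H_0(\Omega)$.

*Proof.* Choose concentric balls with $\operatorname{supp}g\subset\Omega'\Subset\Omega''\Subset\Omega$. For $0<s<1$, cutting off $X_0$ gives $T\in\mathrm{Cont}_0(\Omega'')$ equal to $\delta_s$ on $\Omega'$. Then
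$$g\,(g^{(s)})^{-1}=(gTg^{-1})T^{-1}.$$

By smooth fragmentation, $T$ is a product of maps $T_i\in\mathrm{Cont}_0(O_i)$, where $O_i\Subset\Omega''$ and $g|_{O_i}$ is a uniform limit of contact embeddings $f_{i,j}$. Since $g(\Omega'')=\Omega''$, the maps $f_{i,j}T_if_{i,j}^{-1}$, extended by the identity, lie in $\mathrm{Cont}_0(\Omega'')$ for large $j$. By Lemma 1(b) they converge uniformly to $gT_ig^{-1}$.

Thus $g(g^{(s)})^{-1}$ lies in the closure of $\mathrm{Cont}_0(\Omega'')$. Let $s\to0$. ∎

## 3. Squeezing

The following proposition is the heart of the paper. It applies to arbitrary topological embeddings.

**Proposition 3.** There are $c_0>0$ and $C_0\ge1$, depending only on $n$, with the following property. Let $K\subset\mathbb H$ be compact and $r>0$. To each embedding $h:N_r(K)\to\mathbb H$ with $|h|\le c_0r$ one can assign a homeomorphism $g=G(h)$ of $\mathbb H$, supported in $N_{r/2}(K)$, such that:

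(a) $d(g^{\pm1}(x),x)\le C_0|h|_{B(x,r)}$ for all $x$;

(b) $|hg^{-1}|_K\le\frac12|h|$;

(c) $G$ is continuous, takes $C^0$-contact embeddings to $C^0$-contact homeomorphisms, and takes smooth families of contact embeddings to smooth families of contactomorphisms.

### 3.1. The conjugating maps

Call a set *separated* if distinct points of it have distance at least $1$. By compactness and left invariance, there is $\nu=\nu(n)$ bounding the size of a separated subset of any ball of radius $6$.

Fix a smooth function $\chi$ equal to $1$ on $B(0,3)$ and compactly supported in $B(0,4)$. Put $\chi_a(x)=\chi(a^{-1}x)$. We will choose $\tau\in(0,1]$ and then an integer $m\ge1$. For a contactomorphism $P$ of $\mathbb H$, define
$$Y_{a,P}=\chi_a\bullet P_*X_a,\qquad \psi_{a,P}=\exp(\tau Y_{a,P}),$$
where $\exp(\tau Y)$ is the time-$\tau$ map of $Y$.

Fix $x\in\mathbb H$. Define increasing sets of contactomorphisms by $\mathcal P_0=\{\mathrm{id}\}$ and
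$$\mathcal P_i=\bigl\{P\phi_a^t,\ \ \psi_{a,P}P\phi_a^t\ :\ P\in\mathcal P_{i-1},\ a\in B(x,6),\ 0\le t\le m\tau\bigr\}.$$
Call the elements of $\mathcal P_\nu$ *admissible at $x$*.

**Lemma 4.** One can choose $\tau$ depending only on $n$ so that the following hold for all $m$ and $x$.

(i) If $P\in\mathcal P_i$, $i\le\nu$, is constructed using the times $t_1,\dots,t_i$, then $\operatorname{Lip}(P)\le2e^{-(t_1+\dots+t_i)}$.

(ii) If $P\in\mathcal P_{\nu-1}$, $a\in B(x,6)$ and $|t|\le\tau$, then $|\exp(tY_{a,P})|<1/(2\nu)$.

(iii) There is $\rho=\rho(n,m)$ such that $d(P^{-1}(y),y)\le\rho$ for all $P\in\mathcal P_\nu$ and $y\in B(x,2)$.

*Proof.* By left invariance take $x=0$. For $a\in B(0,6)$ and $t\ge0$, the map $\phi_a^t$ sends $B(0,R)$ into $B(0,R+12)$. Hence a composition $A$ of at most $\nu-1$ such maps sends $B(0,6)$ into $B(0,12\nu)$, regardless of the times.

For parameters $a_j,b_j\in\overline{B(0,12\nu)}$, $1\le j\le\nu$, consider the recursion
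$$\Psi_0=\mathrm{id},\qquad Y_j=\chi_{a_j}\bullet(\Psi_{j-1})_*X_{b_j},\qquad \Psi_j=\exp(\tau Y_j)\Psi_{j-1}.\tag{2}$$
We claim that every $P\in\mathcal P_i$ has the form $\Psi_kA$ for some such parameters and some $k\le i$. Here $A$ is the composition of the $i$ contractions used to construct $P$. Indeed, if $P=\Psi_kA$, then (1) gives
$$Y_{a,P}=\chi_a\bullet(\Psi_k)_*X_{A(a)}.$$
This is the field $Y_{k+1}$ with $a_{k+1}=a$ and $b_{k+1}=A(a)$, so the claim follows by induction.

The maps and fields in (2) are supported in one compact set. They depend smoothly on $\tau$ and on the other parameters, which range over a compact set **independent of $m$**. At $\tau=0$, every $\Psi_j$ is the identity. Thus, as $\tau\to0$, the $\Psi_j$ tend uniformly to the identity in $C^1$, and the $Y_j$ remain bounded. For small $\tau$ this gives (ii) and $\operatorname{Lip}(\Psi_j)\le2$, hence (i).

Once $m$ is fixed, the times defining $A$ also range over a compact set. This gives (iii). ∎

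Fix this $\tau$. Then fix $m$ so large that
$$2\ell e^{-m\tau}\le\tfrac12,\qquad\text{where }\ \ell=(2m)^\nu.\tag{3}$$
Now $\ell$ and $\rho$ depend only on $n$.

### 3.2. Words

Consider the free group on symbols $[P]$, one for each contactomorphism $P$ of $\mathbb H$. We call its elements *words* and the maps $P$ *letters*. The symbol $[P]$ will stand for $PhP^{-1}$. In particular, $[\mathrm{id}]$ is a generator and stands for $h$.

Two letters $P,Q$ are *equivalent over* an open set $V$ if $P^{-1}|_V=Q^{-1}|_V$. Two words are equivalent over $V$ if they have the same image in the free group on the equivalence classes. We write $\sim$ for both relations.

For $a\in\mathbb H$, define an endomorphism $D_a$ of the free group by
$$D_a[P]=[\psi P_0]\,[P_1]^{-1}[\psi P_1]\cdots[P_{m-1}]^{-1}[\psi P_{m-1}],\tag{4}$$
where $P_j=P\phi_a^{j\tau}$ and $\psi=\psi_{a,P}$. For a finite ordered set $J=(a_1,\dots,a_k)$ put
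$$W_J=D_{a_k}\cdots D_{a_1}[\mathrm{id}],\qquad W_\emptyset=[\mathrm{id}].$$
If $J\subset B(x,6)$ and $k\le\nu$, then $W_J$ has length at most $(2m-1)^\nu<\ell$, and its letters are admissible at $x$.

**Lemma 5.** Let $J\subset B(x,6)$ be an ordered set of at most $\nu$ points, and let $y\in\mathbb H$.

(i) If $J\cap B(y,5)\subset J'\subset J$, with the induced order, then $W_J\sim W_{J'}$ over $B(y,\frac12)$.

(ii) If $J$ meets $B(y,2)$, then $W_J$ is equivalent over $B(y,\frac12)$ to a word of length less than $\ell$ whose letters are admissible at $x$ and have Lipschitz constant at most $2e^{-m\tau}$.

*Proof.* Put $V_i=B(y,1-\frac{i}{2\nu})$ for $0\le i\le\nu$. Let $1\le i\le\nu$, $P,Q\in\mathcal P_{i-1}$ and $a\in B(x,6)$. By Lemma 4(ii), trajectories of $Y_{a,P}$ starting in $V_i$ stay in $V_{i-1}$ for $|t|\le\tau$. We make three observations.

1. *If $P\sim Q$ over $V_{i-1}$, then $D_a[P]\sim D_a[Q]$ over $V_i$.* On $V_{i-1}$ we have $P_*X_a=Q_*X_a$, hence $Y_{a,P}=Y_{a,Q}$. Thus $\psi_{a,P}^{-1}$ and $\psi_{a,Q}^{-1}$ agree on $V_i$ and send it into $V_{i-1}$. Corresponding letters in (4) are therefore equivalent over $V_i$.

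2. *If $d(a,y)\ge5$, then $D_a[P]\sim[P]$ over $V_i$.* Here $\psi$ is the identity on $V_0$. So $\psi P_j\sim P_j$, and (4) cancels to $[P]$.

3. *If $d(a,y)<2$, then $D_a[P]\sim[P\phi_a^{m\tau}]$ over $V_i$.* Here $Y_{a,P}=P_*X_a$ on $V_0$, so $\psi^{-1}=P\phi_a^{-\tau}P^{-1}$ on $V_i$. Thus $\psi P_j\sim P_{j+1}$, and (4) cancels to $[P_m]$.

For (i), compare the two constructions after each element of $J$, omitting the step for $J'$ when that element is absent. After $i$ steps, both words have letters in $\mathcal P_i$. By observations 1 and 2 and induction, they are equivalent over $V_i$.

For (ii), choose $a_i\in J\cap B(y,2)$. Replace the step $D_{a_i}$ by the substitution $[P]\mapsto[P\phi_{a_i}^{m\tau}]$. By observations 3 and 1, the resulting word is equivalent to $W_J$ over $V_\nu$. Every one of its letters is constructed with $t_i=m\tau$. Apply Lemma 4(i). ∎

### 3.3. Proof of Proposition 3

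Conjugating by a dilation, we may assume $r=\rho+12$. Define $c_0$ by $c_0(\rho+12)=1/(8\ell)$, and put $C_0=2\ell$.

**Evaluating words.** Let $x\in N_7(K)$, let $P$ be admissible at $x$, and let $y\in B(x,2)$. By Lemma 4(iii), the ball $B(P^{-1}y,1)$ lies in $N_r(K)\cap B(x,r)$. By Lemma 1(a), both $h$ and $h^{-1}$ are defined at $P^{-1}y$, and
$$d(Ph^{\pm1}P^{-1}(y),y)\le\operatorname{Lip}(P)\,|h|_{B(x,r)}\le\frac1{4\ell}.\tag{5}$$

Let $w$ be a word of length at most $\ell$ in letters admissible at $x$. Substituting $PhP^{-1}$ for $[P]$ defines a map $w(h)$ on $B(x,1)$. By (5), all intermediate points in the evaluation at $y$ lie in $B(y,\frac12)$.

If $w'$ is another such word and $y\in B(x,1)$, then
$$w\sim w'\text{ over }B(y,\tfrac12)\quad\Longrightarrow\quad w(h)(y)=w'(h)(y).\tag{6}$$
To see this, note that consecutive intermediate points $u,u'$ satisfy $P^{-1}(u')=h^{\pm1}(P^{-1}(u))$. This relation involves only the restriction of $P^{-1}$ to $B(y,\frac12)$. So neither replacing a letter by an equivalent one nor deleting an adjacent inverse pair changes the endpoint. Equivalent words reduce to the same word by these operations.

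**Defining $g$.** Choose a maximal separated subset $\Lambda\subset K$, and order it. For $y\in N_7(K)$, put $J(y)=\Lambda\cap B(y,5)$ and
$$g(y)=\bigl(W_{J(y)}^{-1}[\mathrm{id}]\bigr)(h)(y),\qquad
g'(y)=\bigl([\mathrm{id}]^{-1}W_{J(y)}\bigr)(h)(y).$$
Both words are trivial if $y\notin N_5(K)$. Extend $g$ and $g'$ by the identity outside $N_7(K)$.

Let $x\in N_6(K)$ and $J=\Lambda\cap B(x,6)$. For $y\in B(x,1)$ we have $J(y)=J\cap B(y,5)$. Lemma 5(i) and (6) therefore give
$$g=\bigl(W_J^{-1}[\mathrm{id}]\bigr)(h),\qquad g'=\bigl([\mathrm{id}]^{-1}W_J\bigr)(h)\qquad\text{on }B(x,1).\tag{7}$$
Thus $g$ and $g'$ are continuous. Since $g(x),g'(x)\in B(x,1)$, formula (7) also gives $g'g(x)=gg'(x)=x$. Hence $g$ is a homeomorphism with inverse $g'$, supported in $\overline{N_5(K)}\subset N_{r/2}(K)$.

**Checking the conclusions.** Summing (5) gives (a).

By (7), $g$ is locally a finite composition of $h$, $h^{-1}$ and fixed contactomorphisms. Neither the formula nor the neighbourhood depends on $h$. Together with Lemma 1(b), this gives (c).

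Finally, let $y\in K$. By maximality, $\Lambda$ meets $B(y,1)$. We have $hg^{-1}(y)=W_{J(y)}(h)(y)$. By Lemma 5(ii), (6), (5) and (3),
$$d(hg^{-1}(y),y)\le2\ell e^{-m\tau}|h|\le\tfrac12|h|.$$
This is (b). ∎

## 4. Extension in a chart

**Proposition 6.** There are $c_1,C_1>0$, depending only on $n$ and satisfying $c_1C_1\le\frac14$, with the following property. Let $K\subset\mathbb H$ be compact and $\eta>0$. To each embedding $h:N_{2\eta}(K)\to\mathbb H$ with $|h|\le c_1\eta$ one can assign homeomorphisms $E_k(h)$ of $\mathbb H$, for $k=0,1,\dots,\infty$, supported in $\overline{N_{7\eta/4}(K)}$, such that:

(a) $|E_k(h)|\le C_1|h|$, and $E_k(h)(x)\to E_\infty(h)(x)$ uniformly in $x$ and $h$;

(b) $E_\infty(h)=h$ on $K$;

(c) every $E_k(h)$ fixes $x$ if $|h|_{B(x,\eta)}=0$;

(d) for $k<\infty$, the operator $E_k$ has the properties in Proposition 3(c), and $h_k=hE_k(h)^{-1}$ satisfies
$$|h_k|_{N_\eta(K)}\le2^{-k}|h|,\qquad d(h_k(x),x)\le(1+C_0)^k|h|_{B(x,\eta)}.$$

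In particular, $E_\infty$ is continuous.

*Proof.* Put $C_1=2C_0$ and $c_1=\min\{c_0/2,\,1/(4C_1)\}$. Set
$$O_k=N_{(1+2^{-k})\eta}(K),\qquad r_k=2^{-k-1}\eta.$$
Then $N_{r_k}(\overline{O_{k+1}})\subset O_k$. Let $G_k$ be the operator of Proposition 3 for $\overline{O_{k+1}}$ and $r_k$. Define
$$h_0=h,\qquad g_k=G_k(h_k),\qquad h_{k+1}=h_kg_k^{-1},\qquad E_k=g_{k-1}\cdots g_0.$$

Each $g_k$ is supported in $O_k\cap N_{7\eta/4}(K)$. So each $h_k$ is an embedding of $O_0$, and $h=h_kE_k$ there. Inductively, Proposition 3(b) gives
$$|h_k|_{O_k}\le2^{-k}|h|\le c_0r_k,$$
so the construction continues for all $k$. Moreover $|g_k|\le C_02^{-k}|h|<r_k$. Hence $E_k$ converges uniformly to a continuous map $E_\infty$, with
$$d(E_k(x),E_\infty(x))\le C_12^{-k}|h|<2^{-k}\eta.\tag{8}$$

We check that $E_\infty$ is injective. Let $p=E_\infty(x)$.

- Suppose $d(p,K)\le\eta$. By (8), $E_k(x)\in O_k$ for every $k\ge0$. Therefore $h(x)=h_k(E_k(x))\to p$, so $h(x)=p$.
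- Suppose $d(p,K)>\eta$. Then $E_k(x)\notin O_k$ for large $k$, so $E_k(x)=p$ for all large $k$.

In either case $p$ determines $x$. The map $E_\infty$ is also surjective, being a uniform limit of homeomorphisms with a common compact support. It is therefore a homeomorphism. This proves (a). For $x\in K$ the first case applies, which gives (b).

Finally, Proposition 3(a) and $|g_k|<r_k$ give
$$d(g_k(x),x)\le C_0|h_k|_{B(x,r_k)},\qquad d(h_{k+1}(x),x)\le(1+C_0)|h_k|_{B(x,r_k)}.$$
Since $\sum r_k=\eta$, induction gives (c) and the last estimate in (d). The properties in Proposition 3(c) pass through each finite stage of the construction. ∎

For a small smooth isotopy, the infinite construction can be avoided.

**Proposition 7.** There is $c_2=c_2(n)>0$ with the following property. Let $K\subset\mathbb H$ be compact. Let $h_t:N_{2\eta}(K)\to\mathbb H$, $t\in[0,1]$, be a smooth family of contact embeddings starting at the inclusion, with $\varepsilon=\sup_t|h_t|\le c_2\eta$.

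Then there is a smooth contact isotopy $F_t$, starting at the identity and compactly supported in $N_{3\eta}(K)$, such that $F_t=h_t$ on $K$ and $|F_t|\le(C_1+1)\varepsilon$. It fixes $x$ if $|h_t|_{B(x,2\eta)}=0$ for all $t$.

*Proof.* Take $c_2=\min\{c_1,\,1/(20(C_1+1))\}$, and assume $\varepsilon>0$. Put
$$e_{k,t}=E_k(h_t),\qquad f_{k,t}=h_te_{k,t}^{-1}.$$
We will split the remainder $f_{k,t}$ into short time steps and give each step a very small smooth extension.

**Global versions of the steps.** By Lemma 1(a), the contact vector fields generating $t\mapsto h_s^{-1}h_t$ are defined on $N_{3\eta/2}(K)$. Cut them off with a fixed function that is compactly supported there and equals $1$ on $N_{5\eta/4}(K)$. Integrating from time $s$ gives a smooth family of contactomorphisms $u_{s,t}$, with $u_{s,s}=\mathrm{id}$ and $u_{s,t}=h_s^{-1}h_t$ on $N_\eta(K)$.

The map
$$v_{k,s,t}=e_{k,s}u_{s,t}e_{k,t}^{-1}$$
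is supported in $N_{2\eta}(K)$ and equals $f_{k,s}^{-1}f_{k,t}$ on $N_{\eta/2}(K)$. For finite $k$ it is smooth in all variables. Proposition 6(d) and Lemma 1(a) give
$$|v_{k,s,t}|_{N_{\eta/2}(K)}\le2^{1-k}\varepsilon.\tag{9}$$

Put $\eta'=\eta/20$. The family $v_{k,s,t}$ is continuous on the compact space $\{0,1,\dots,\infty\}\times[0,1]^2$, and is the identity when $s=t$. Hence there is an integer $Q$, **independent of $k$**, such that $|v_{k,s,t}|\le c_1\eta'$ whenever $|s-t|\le1/Q$.

**Making the steps small everywhere.** Let $E'_l$ be the operators of Proposition 6 for $\eta'$ and
$$K'=\overline{N_{3\eta}(K)}\setminus N_{\eta/4}(K).$$
For finite $k,l$ and $|s-t|\le1/Q$, put $w_{s,t}=v_{k,s,t}\,E'_l(v_{k,s,t})^{-1}$. This is a smooth family of contactomorphisms. By Proposition 6 and (9), the map $w_{s,t}$:

- equals $v_{k,s,t}$ on $N_{\eta/8}(K)$;
- is the identity outside $N_{2\eta+\eta'}(K)$;
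- moves points of $K'$ by at most $2^{-l}c_1\eta'$;
- moves points of $N_{\eta/4}(K)$ by at most $(1+C_0)^l2^{1-k}\varepsilon$.

Choose $l$, and then $k$, so that $|w_{s,t}|\le\varepsilon/Q$ for all these $s,t$. Define
$$F_t=w_{0,\,t/Q}\;w_{t/Q,\,2t/Q}\cdots w_{(Q-1)t/Q,\,t}\;e_{k,t}.$$
Then $F_0=\mathrm{id}$ and $|F_t|\le(C_1+1)\varepsilon$. Starting from $K$, all intermediate points stay in $N_{\eta/8}(K)$. So on $K$ the product telescopes to $f_{k,0}^{-1}f_{k,t}e_{k,t}=h_t$.

If $|h_t|_{B(x,2\eta)}=0$ for all $t$, then all the maps $e_{k,t}$, $u_{s,t}$ and $v_{k,s,t}$ are the identity on $B(x,\eta)$. By Proposition 6(c), each $w_{s,t}$ fixes $x$. Hence so does $F_t$. ∎

## 5. Proofs of Theorems B and C

Cover $K$ by finitely many Darboux balls, each contained in some $U_i$, and order them according to $i$. Consecutive factors belonging to the same $U_i$ can be multiplied together. We may therefore assume that each $U_i$ is a Darboux ball.

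Choose compact sets $K_i\subset U_i$ covering $K$. Choose $0<\sigma<\eta/q$ such that
$$L_i=\overline{N_{q\sigma}(K_i)}$$
is a compact subset of $U_i$.

In the chart $U_i$, apply Proposition 6 to $L_i$ with a small parameter $\eta_i$. Choose $\eta_i$ so that the Heisenberg $4\eta_i$-neighbourhood of $L_i$ is relatively compact in $U_i$, and Heisenberg balls of radius $2\eta_i$ centred in that neighbourhood lie in the concentric $\sigma$-balls of $M$.

We obtain a continuous operator $\mathcal E_i$ on all sufficiently small $C^0$-contact embeddings $f:U\to M$, satisfying
$$\mathcal E_i(f)=f\ \text{ on }L_i,\qquad |\mathcal E_i(f)|\le C'|f|,\qquad \mathcal E_i(f)(x)=x\ \text{ if }|f|_{B(x,\sigma)}=0.\tag{10}$$
The finite stages $E_k(f)$ are $C^0$-contact and compactly supported in one smaller concentric ball. By Lemma 2 applied to that ball, their limit $\mathcal E_i(f)$ belongs to $\mathcal H_0(U_i)$.

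Now put
$$f_0=h,\qquad g_i=\mathcal E_i(f_{i-1}),\qquad f_i=g_i^{-1}f_{i-1}.$$
Each $f_i$ is $C^0$-contact and satisfies $|f_i|\le(1+C')^i|h|$. So all steps are defined when $|h|$ is small, and conclusions 2 and 4 hold.

By (10) and induction, $f_i$ is the identity on
$$N_{(q+1-i)\sigma}(K_1\cup\dots\cup K_i).$$
Since $h=g_1\cdots g_qf_q$, conclusion 1 follows.

If $|h|_{B(x,\eta)}=0$, then (10) inductively gives $|f_i|_{B(x,\eta-i\sigma)}=0$ and $g_i(x)=x$. This is conclusion 3, and Theorem B is proved.

For Theorem C, run the same induction on smooth families, using Proposition 7 in place of Proposition 6. It supplies the three properties in (10), with displacements replaced by their suprema over $t$. ∎

## 6. Proofs of Theorems A and D

### Local contractibility

Let $M$ be closed. Apply Theorem B with $K=M$ and a finite cover by Darboux balls. Every sufficiently small $h\in\mathcal H^{\rm loc}(M)$ is a product $g_1\cdots g_q$, and so lies in $\mathcal H_0(M)$. Thus $\mathcal H_0(M)$ is an open subgroup. It is connected, being the closure of $\mathrm{Cont}_0(M)$, so it is the identity component.

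Apply the Alexander trick to each factor in its own ball:
$$(h,s)\longmapsto g_1^{(s)}\cdots g_q^{(s)},\qquad 0\le s\le1.$$
This map is continuous and takes values in $\mathcal H_0(M)$. It joins the identity to $h$, is constant when $h=\mathrm{id}$, and has displacement at most a constant times $|h|$. This proves Theorem A(1).

### Fragmentation

Let $h\in\mathcal H_0(M)$ be the limit of $\varphi_j\in\mathrm{Cont}_0(V)$, with $V\Subset M$. The maps $\varphi_j^{-1}h$ are supported in $\overline V$ and tend to the identity.

Choose $\eta$ so that $K=\overline{N_\eta(\overline V)}$ is compact. Apply Theorem B to finitely many members of the given cover that cover $K$. For large $j$ we get $\varphi_j^{-1}h=g_1\cdots g_q$ on $K$. By conclusion 3, both sides are the identity outside $K$. Smooth fragmentation of $\varphi_j$ completes the proof of Theorem A(2).

### Simplicity

Given fragmentation, we follow the classical argument of Anderson [A] and Fisher [Fi]. Write $[a,b]=aba^{-1}b^{-1}$.

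Let $\mathcal N$ be a normal subgroup of $\mathcal H_0(M)$ containing some $f\ne\mathrm{id}$. Choose a Darboux ball $\Omega$ with $f(\Omega)\cap\Omega=\emptyset$. For $a,b\in\mathcal H_0(\Omega)$, the map $fa^{-1}f^{-1}$ commutes with both $a$ and $b$. Hence
$$[a,b]=[[a,f],b]\in\mathcal N.$$

Choose $T\in\mathrm{Cont}_0(\Omega)$ equal to $\delta_{1/2}$ near $0$. Choose a nonempty open set $V$ near $0$ such that the sets $T^k(\overline V)$, $k\ge0$, are disjoint and converge to $0$. For $g\in\mathcal H_0(V)$, the infinite product
$$a=\prod_{k\ge0}T^kgT^{-k}$$
is a homeomorphism and is the uniform limit of its partial products. These all lie in $\mathcal H_0(\Omega')$ for one $\Omega'\Subset\Omega$, so $a\in\mathcal H_0(\Omega)$. Thus $g=[a,T]\in\mathcal N$.

By normality, $\mathcal N$ contains $\mathcal H_0(\varphi(V))$ for every $\varphi\in\mathrm{Cont}_0(M)$. The sets $\varphi(V)$ cover $M$. Theorem A(2) gives $\mathcal N=\mathcal H_0(M)$. This completes the proof of Theorem A. ∎

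### Isotopy extension

Choose an open set $U'$ with $K\subset U'\Subset U$. For each $s\in[0,1]$, apply Theorem B to the maps $h_th_s^{-1}$ on $h_s(U')$, with compact set $h_s(K)$. On a relatively open interval $I_s\ni s$ we obtain a continuous path $A_{s,t}\in\mathcal H_0(M)$, with fixed compact support, such that $A_{s,t}h_s=h_t$ on $K$.

Choose a partition of $[0,1]$ with $[t_j,t_{j+1}]\subset I_{s_j}$. Starting with $H_0=\mathrm{id}$, set
$$H_t=A_{s_j,t}A_{s_j,t_j}^{-1}H_{t_j}\qquad(t_j\le t\le t_{j+1}).$$
Then $H_t=h_t$ on $K$. This proves Theorem D(1).

### Smooth approximation

Let $M$ be closed. We first prove the following, for a constant $C$.

> $(*)$ Every sufficiently small $h\in\mathcal H_0(M)$ is a limit of endpoints of smooth contact isotopies that start at the identity and have displacement at most $C|h|$.

Assume $h\ne\mathrm{id}$, and write $h=g_1\cdots g_q$ as in the proof of local contractibility. Approximate each $g_i$ closely by a smooth $\gamma_i$ compactly supported in the same ball. As $s$ decreases from $1$ to a small $s_0>0$, the maps $\gamma_i(\gamma_i^{(s)})^{-1}$ form a smooth contact isotopy. It starts at the identity, has displacement at most $2|\gamma_i|$ in the chart, and ends arbitrarily close to $\gamma_i$. The product of these isotopies proves $(*)$.

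For Theorem D(2), first let $|h|$ be small. Starting with $\Phi_0=\mathrm{id}$, apply $(*)$ to $h\Phi_j^{-1}$ and compose on the right with $\Phi_j$. This gives smooth contactomorphisms $\Phi_j$ with
$$|h\Phi_j^{-1}|\le2^{-j}|h|,$$
and smooth contact isotopies from $\Phi_j$ to $\Phi_{j+1}$ that stay within $C2^{-j}|h|$ of $\Phi_j$. Make these isotopies stationary near their ends and concatenate them on $[0,1)$. The result converges to $h$ and has displacement at most $(C+2)|h|$. For general $h$, begin with a smooth isotopy ending sufficiently close to $h$.

For Theorem D(3), note that the given path $h_t$ lies in $\mathcal H_0(M)$ by Theorem A(1). Given a small $\varepsilon>0$, choose a partition with $|h_th_{t_j}^{-1}|\le\varepsilon$ on $[t_j,t_{j+1}]$. Suppose a smooth isotopy has been constructed up to time $t_j$, with endpoint $\Phi_j$ within $\varepsilon$ of $h_{t_j}$. Apply $(*)$ to $h_{t_{j+1}}\Phi_j^{-1}$ to continue it to an endpoint within $\varepsilon$ of $h_{t_{j+1}}$. With stationary junctions, the resulting isotopy is smooth and stays within $(2C+2)\varepsilon$ of $h_t$. ∎

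## 7. Localization and coisotropic rigidity

**Corollary E.** Let $f$ be a $C^0$-contact embedding between contact manifolds, and let $x$ lie in its domain. There are a Darboux ball $\Omega\ni x$, a smooth contact embedding $\varphi$ of $\Omega$, and $g\in\mathcal H_0(\Omega)$ such that $f=\varphi g$ near $x$.

*Proof.* Choose $\Omega$ so that $f$ is a uniform limit of contact embeddings $\varphi_j$ near $\overline\Omega$. By Lemma 1(b), the maps $\varphi_j^{-1}f$ are eventually defined on $\Omega$ and converge uniformly to the inclusion. Apply Theorem B with $U=\Omega$ and $K$ a compact neighbourhood of $x$. ∎

A submanifold $\Sigma$ is *coisotropic* if $T_x\Sigma\cap\xi_x$ is coisotropic in $\xi_x$ for every $x\in\Sigma$. One asks whether its image under a contact homeomorphism, when smooth, must be coisotropic. Usher [U] proved this under a lower bound on conformal factors, following Rosen and Zhang. Dimitroglou Rizell and Sullivan [DS] proved it for properly embedded Legendrians.

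The preprint [AIKL, Theorem 1.1] states the following for the cosphere bundle of a closed manifold. If a homeomorphism is a uniform limit of coorientation-preserving contactomorphisms, and sends a locally closed coisotropic submanifold to a smooth submanifold, then that image is coisotropic. Its authors note that the non-properly embedded Legendrian case conflicts with a preprint of Stokić. Only the next corollary depends on their theorem.

**Corollary F (given [AIKL, Theorem 1.1]).** Let $f$ be a $C^0$-contact embedding between arbitrary contact manifolds. If $\Sigma$ is a coisotropic submanifold of its domain and $f(\Sigma)$ is smooth, then $f(\Sigma)$ is coisotropic.

*Proof.* On a neighbourhood $V$ of a point of $\Sigma$, write $f=\varphi g$ as in Corollary E. By dilation and Darboux's theorem, $\Omega$ contact embeds in $S^*S^{n+1}$. Extended by the identity, $g$ belongs to $\mathcal H_0(S^*S^{n+1})$. The submanifold $g(\Sigma\cap V)=\varphi^{-1}f(\Sigma\cap V)$ is smooth, so the cited theorem shows that it is coisotropic. Hence so is $f(\Sigma\cap V)$. ∎
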